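\documentclass[aps,pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Proof of finite-temperature condensation in the Bose--Hubbard model\\
on the three cubic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bose--Hubbard model on the simple, body-centered and face-centered cubic lattices has a Bose--Einstein condensate at positive temperature in the thermodynamic limit. The result holds in the explicit region $\mu>-zt$, $GU<zt+\sqrt{zt(\mu+zt)}$, where $z$ is the coordination number and $G$ is the Watson integral of the lattice. It covers every filling, including one boson per site, for $U/t\le3.95$, $5.74$ and $8.92$, respectively. At large filling it reaches interactions proportional to the filling. In the quantum rotor regime we bound the critical temperature above and below by constant multiples of $zt\mu/U$. The proof inserts a random open worldline into the statistical sum and does not use reflection positivity.
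\end{abstract}

\maketitle

\section{Introduction}

Repulsive bosons on a three-dimensional lattice are expected to condense at low temperature, unless the interaction pins them into a Mott insulator \cite{fisher}. Both phases are seen in optical lattices \cite{greiner}, and the measured critical temperature has been compared with simulations \cite{trotzky}. The theory of the superfluid phase nevertheless rests on approximations and numerics. Zaleski and Kope\'c \cite{zk} computed its finite-temperature boundary for the simple cubic (SC), body-centered cubic (BCC) and face-centered cubic (FCC) lattices. Their quantum rotor method drops amplitude fluctuations and imposes the unit modulus of the phase field only on average. For the Bose--Hubbard Hamiltonian itself, with finite repulsion and nearest-neighbor hopping, we know of no proof that the critical temperature is positive, or that the ground state condenses.

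Our goal is to establish the superfluid phase on these three lattices with no approximation. We take off-diagonal long-range order as its criterion. We prove this order in an explicit region of the phase diagram, uniformly down to zero temperature. The geometry enters the region through the coordination number and one lattice integral. We also prove an explicit criterion for the normal phase. At large filling the two results together fix the critical temperature up to a constant factor.

Section II defines the model and reviews what is known about it. Section III develops the worldline method and derives the lower bound on the condensate. Section IV gives the resulting phase diagrams and temperature bounds, and Section V concludes. Two auxiliary lemmas are proved in the Appendix.

\section{Model Hamiltonian}

Let $\mathcal D$ be the set of vectors obtained by permutations and sign changes from $(1,0,0)$ for SC, $(1,1,1)$ for BCC and $(1,1,0)$ for FCC. It has $z=6,8,12$ elements and generates a lattice $X$ with $2\mathbb Z^3\subset X\subset\mathbb Z^3$. We write $A$ for the adjacency matrix of $X$ and put
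\begin{equation}
\lambda(\mathbf k)=\frac1z\sum_{d\in\mathcal D}\cos(\mathbf k\cdot d),\qquad
G=\int_{[-\pi,\pi]^3}\frac{d^3k}{(2\pi)^3}\,\frac1{1-\lambda(\mathbf k)} .
\end{equation}
The diagonal elements of $(z-A)^{-1}$ equal $G/z$. On the torus $\Lambda=X/L\mathbb Z^3$, with $L$ even, the Hamiltonian is
\begin{equation}
H=-t\sum_{\langle x,y\rangle}\left(a_x^\dagger a_y+a_y^\dagger a_x\right)+\sum_xE(n_x),\qquad
E(n)=\frac U2n(n-1)-\mu n,
\label{ham}
\end{equation}
with $t,U>0$ and no restriction on the occupations $n_x=a_x^\dagger a_x$. For a configuration $n=(n_x)$ we write $E(n)=\sum_xE(n_x)$, and $e_x$ denotes one particle at $x$. We use the grand canonical state with $k_B=1$, $\beta=1/T$ and $Z=\Tr e^{-\beta H}$. The condensate density is
\begin{equation}
\rho_0=\frac{\langle b^\dagger b\rangle}{|\Lambda|},\qquad b=|\Lambda|^{-1/2}\sum_xa_x .
\end{equation}
The system \emph{condenses} if $\liminf_{L\to\infty}\rho_0>0$.

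The phase diagram of Eq.~\eqref{ham} is known accurately from quantum Monte Carlo on the SC lattice \cite{qmc}. Rigorous results are fewer. Reflection positivity gives condensation of hard-core bosons at half filling \cite{dls,kls,alssy}. Perturbation theory reaches the insulating phase of hard-core models \cite{ffu}, and cluster expansions reach high temperatures \cite{tkg}. The dilute ground-state energy is known on Bravais lattices \cite{mnw}. Mean-field theory is exact for infinite-range hopping \cite{bd} and gives the ground-state energy as $z\to\infty$ \cite{fpp}. The Mott--superfluid transition of the mean-field functional was proved recently in Ref.~\cite{flpp}, which describes the transition of the lattice model as expected.

The closest results are the recent proofs of condensation in dilute continuum gases \cite{oai}. They average a change of the path measure over random routes, and bound a second moment by the encounters of two routes. We use this general strategy. It goes back to unpredictable paths \cite{bpp,hm} and their applications in probability and classical spin systems \cite{ps,abbe,gs}. The new step here is an exact operator description of an encounter, given in Sec.~\ref{sec:cost}. It needs neither diluteness nor estimates of the local density, and it produces an explicit threshold.

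\section{Open-worldline formulation}
\label{sec:method}

Throughout this section we assume that there are numbers $\theta\in(0,1)$, $\chi\in(0,1]$, $r>0$ and an integer $q\ge0$ such that
\begin{align}
(q+2)\,GU&\le2\theta zr,\label{cond1}\\
\kappa\equiv(q+1)\mu-\frac U2q(q-1)+2zr-\frac{zr^2}{t}&\ge\chi r.\label{cond2}
\end{align}
The number $r$ will be the hopping amplitude of an inserted particle. The simplest choice is $r=t$, $q=0$, for which $\kappa=\mu+zt$. Positive constants $c,C$ depend only on $\theta$ and the lattice, and may change from line to line. A small number $\delta$ and then a large integer $R$ will be fixed in Sec.~\ref{sec:lro}; the constants do not depend on them.

\subsection{Statistical sum and inserted worldline}

A \emph{closed history} $\omega$ is a $\beta$-periodic configuration $n(\tau)\ge0$ that changes by finitely many nearest-neighbor hops. The Dyson expansion in $t$ gives
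\begin{equation}
Z=\int d\omega\,W(\omega),\qquad
W=e^{-\int_0^\beta E(n(\tau))d\tau}\prod_{\text{hops }v\to w}t\sqrt{n_v(n_w+1)} .
\label{weight}
\end{equation}
Here the occupations are read just before each hop. The measure $d\omega$ sums over the discrete data and integrates over the ordered hop times.

An \emph{open history} $m$, as in the worm algorithm \cite{worm}, also gains a particle at the site $0$ at time $0$ and loses one at a site $y\ne0$ at a time $\tau_*\in[0,\beta)$. Define $W(m)>0$ by the same formula and put $Z_y=\int dm\,W(m)$. The nonzero matrix elements of $a$ and $a^\dagger$ are at least one, so
\begin{equation}
g(y)\equiv\frac1Z\Tr\left[e^{-(\beta-\tau_*)H}a_ye^{-\tau_*H}a_0^\dagger\right]\ge\frac{Z_y}{Z}.
\end{equation}
All $g(y)$ are nonnegative. By translation invariance their sum is $Z^{-1}\Tr[e^{-(\beta-\tau_*)H}be^{-\tau_*H}b^\dagger]$. This is a convex function of $\tau_*$ with end values $\langle bb^\dagger\rangle$ and $\langle b^\dagger b\rangle$. Hence
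\begin{equation}
|\Lambda|\rho_0+1\ge\sum_{y\ne0}Z_y/Z .
\label{order}
\end{equation}

Let $\gamma$ be a one-particle path from $0$ to $y$ whose duration equals $\tau_*$ modulo $\beta$. Wrapping $\gamma$ around the time circle and adding it to $\omega$ gives an open history $\omega+\gamma$. We write $\gamma\subset m$ if $m$ arises in this way. For any probability density $p(\gamma)$ put
\begin{equation}
F(m)=\sum_{\gamma\subset m}p(\gamma)\,W(m-\gamma).
\label{F}
\end{equation}
The change of variables $(m,\gamma)\mapsto(\omega,\gamma)$ only divides the hop times into two groups, so it preserves the measure. Thus $\int F\,dm=Z$, and the Cauchy--Schwarz inequality gives
\begin{equation}
Z^2\le Z_y\int dm\,\frac{F(m)^2}{W(m)} .
\label{cs}
\end{equation}
We shall choose $p$ so that the integral is at most $Z$ times a factor independent of $L$.

\subsection{Guided paths}

The path will move inside a box that follows a random guide. Let $B=\{u\in X:|u|_\infty<R\}$, and let $A_B$ be the restriction of $A$ to $B$. Put
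\begin{equation}
\alpha=\frac\pi{2R},\qquad \lambda_R=\lambda(\alpha,\alpha,\alpha),\qquad
h=r\,(z\lambda_R-A_B),\qquad f(u)\propto\prod_{i=1}^3\cos(\alpha u_i).
\end{equation}
The function $f$ is positive and normalized in $\ell^2(B)$, and is extended by zero. Note that $1-\lambda_R\le C/R^2$.

\begin{lemma}\label{box}
For $R\ge4$ the following hold.

(a) $hf=0$, and $h\ge cr/R^2$ on the orthogonal complement of $f$.

(b) $f(0)\ge cR^{-3/2}$ and $f\ge cR^{-9/2}$ on $B$. For $s\in2\mathbb Z^3$, $\langle f,f(\cdot-s)\rangle\ge1-C|s|^2/R^2$.

(c) For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $\varphi\in\ell^2(B)$ and $u\in B$,
\[
|\varphi(u)|^2\le(1+\varepsilon)\frac G{zr}\langle\varphi,h\varphi\rangle+C_\varepsilon R^{-3}\|\varphi\|^2 .
\]
\end{lemma}

Set $\ell_0=C_1R^2\ln R/r$. By (a) and (b), the constant $C_1$ can be chosen so that for all $\ell\ge\ell_0$
\begin{equation}
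e^{-\ell h}(u,v)\ge\Big(1-\frac1R\Big)f(u)f(v),\qquad
\Tr e^{-(1-\theta)\ell h/2}\le1+\frac1R,\qquad
|B|\,e^{-\ell r/R^2}\le\frac1R .
\label{mix}
\end{equation}
We assume that the temperature is low enough that
\begin{equation}
M\equiv\lfloor\beta/\ell_0\rfloor\ge5/\delta .
\label{lowT}
\end{equation}
The time circle is cut into $M$ \emph{slices} of length $\ell=\beta/M\in[\ell_0,2\ell_0]$.

The guide is built from the following version of the unpredictable paths of Refs.~\cite{bpp,hm}.

\begin{lemma}\label{guide}
There are a random sequence $Y_j\in\mathbb R^2$, with $Y_0=0$ and $|Y_{j+1}-Y_j|_\infty\le5$, and an absolute constant $c_0>0$ with the following property. Let $Y'$ be an independent copy, $D\ge1$, and $N_D=\#\{j\ge0:|Y_j-Y_j'|_\infty\le D\}$. Then $\mathbb E\exp(c_0D^{-3/2}N_D)\le2$.
\end{lemma}

Let $\sigma=\delta R\ge2$ and $J=1+\lfloor L/(100\sigma)\rfloor$. Take $y\in2\mathbb Z^3$ with all three coordinates in $[\sigma(J-1),2\sigma(J-1)]$. For large $L$ there are at least $cL^3$ such sites. The guide is $\Gamma=(x_0,\dots,x_{J-1})$, where $x_j$ is obtained from
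\begin{equation}
\frac{j}{J-1}\,y+\sigma\left(0,Y_{\min(j,J-1-j)}\right)
\end{equation}
by rounding each coordinate to a nearest even integer with a fixed rule. Then $x_0=0$, $x_{J-1}=y$ and $|x_{j+1}-x_j|_\infty\le8\sigma$.

Let $B_j,h_j,f_j$ be the translates of $B,h,f$ by $x_j$. For large $L$ all boxes lie in one cube of side less than $L/2$, so they do not wrap around the torus. Lemma~\ref{box}(b) gives
\begin{equation}
o_j\equiv\langle f_{j-1},f_j\rangle\ge1-C\delta^2 .
\label{overlap}
\end{equation}
The first coordinate of $x_j$ is not random. It follows that the boxes are \emph{separated}: if $|j-j'|\ge M-1$, then box $j$ of any guide and box $j'$ of any guide are at distance at least $\sigma(M-1)-2R\ge2$.

The path has duration $J\ell$, which fixes $\tau_*$ independently of $y$. Given $\Gamma$, its positions $u_j$ at the times $j\ell$ are independent, with $u_0=0$, $u_J=y$, and law $f_{j-1}f_j/o_j$ for $0<j<J$. The piece $\gamma_j$ from $u_j$ to $u_{j+1}$ is a random walk bridge inside $B_j$. Precisely, the weight $P(\gamma_j)=r^{\#\text{hops}}e^{-zr\lambda_R\ell}$ integrates to $e^{-\ell h_j}(u_j,u_{j+1})$, and the density of the whole path is
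\begin{equation}
p_\Gamma(\gamma)=\frac1{f(0)^2\prod_{j=1}^{J-1}o_j}\;
\prod_{j=0}^{J-1}P(\gamma_j)\,\frac{f_j(u_j)f_j(u_{j+1})}{e^{-\ell h_j}(u_j,u_{j+1})} .
\label{density}
\end{equation}
We take $p=\mathbb E\,p_\Gamma$. The integral in Eq.~\eqref{cs} is then the average, over two independent guides, of
\begin{equation}
I(\Gamma,\Gamma')=\int dm\sum_{\gamma,\gamma'\subset m}p_\Gamma(\gamma)\,p_{\Gamma'}(\gamma')\,
\frac{W(m-\gamma)\,W(m-\gamma')}{W(m)} .
\label{I}
\end{equation}
The two paths may share particles and hops of $m$.

\subsection{Cancellation away from encounters}

Fix $\Gamma$ and $\Gamma'$, and mark the objects of the second guide by primes. Call $j$ \emph{active} if $B_j\cap B_j'\ne\emptyset$. Let $\mathcal N$ be the number of active indices; these include $0$ and $J-1$.

For inactive $j$, the pieces $\gamma_j$ and $\gamma_j'$ use different sites and different hops. We can therefore remove both from $m$. Let $\tilde m$ be what remains after doing so for all inactive $j$, and let $\tilde\gamma,\tilde\gamma'$ be the remaining parts of the paths. The history $\tilde m$ can gain or lose particles at the ends of slices; $W$ assigns no factor to these events. We claim that
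\begin{equation}
\frac{W(m-\gamma)W(m-\gamma')}{W(m)}=\frac{W(\tilde m-\tilde\gamma)W(\tilde m-\tilde\gamma')}{W(\tilde m)} .
\label{cancel}
\end{equation}

To see this, split each hop amplitude as $\sqrt{tn_v}\,\sqrt{t(n_w+1)}$. Then $W$ is a product over sites and slices, and each factor depends only on the occupation of one site during one slice. Consider a site of an inactive $B_j$ during the slice $j\bmod M$. By separation, $\gamma'$ does not visit it. The factors of $m-\gamma'$ and $m$ cancel, and the factor of $m-\gamma$ equals that of $\tilde m$. The right side of Eq.~\eqref{cancel} gives the same factor. Sites of an inactive $B_j'$ are treated in the same way, and at all other sites nothing has changed. This proves the claim.

At fixed $\tilde m$ the inactive pieces can now be integrated freely. By Eq.~\eqref{density}, $\gamma_j$ gives exactly $f_j(u_j)f_j(u_{j+1})$, and likewise for $\gamma_j'$. If $j-1$ and $j$ are both inactive, the sum over $u_j,u_j'$ cancels the factor $(o_jo_j')^{-1}$. At most $2\mathcal N$ such factors survive, and we bound them by Eq.~\eqref{overlap}. For active $j$, Eq.~\eqref{mix} bounds the last fraction in Eq.~\eqref{density} by $1+2/R$. All terms are nonnegative, so these bounds can be applied term by term. What remains is the Dyson expansion of a trace:
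\begin{equation}
I(\Gamma,\Gamma')\le CR^6\,e^{C(\delta^2+1/R)\mathcal N}\;
\Tr\left[V_{M-1}e^{-\ell\mathcal H_{M-1}}\cdots V_0e^{-\ell\mathcal H_0}\right].
\label{transfer}
\end{equation}

The operators in Eq.~\eqref{transfer} are as follows. Let $\mathcal A_i$ be the set of active $j\equiv i\pmod M$. The operator $\mathcal H_i$ acts on the space with orthonormal basis $|n;(u_j,u_j')_{j\in\mathcal A_i}\rangle$. Here $n$ is the configuration of $\tilde m$. The \emph{markers} $u_j\in B_j$ and $u_j'\in B_j'$ now denote the current positions of the two paths, and they must sit on occupied sites. The diagonal elements of $\mathcal H_i$ are
\begin{equation}
E\Big(n-\sum_je_{u_j}\Big)+E\Big(n-\sum_je_{u_j'}\Big)-E(n)+2zr\lambda_R|\mathcal A_i| .
\label{diag}
\end{equation}
A hop $v\to w$ has the matrix element
\begin{equation}
-\frac{\zeta\,\zeta'}{t\sqrt{n_v(n_w+1)}} .
\label{offdiag}
\end{equation}
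If an unprimed marker moves with the hop, staying in its box, then $\zeta=r$. Otherwise $\zeta$ is the hop amplitude of Eq.~\eqref{weight} in the configuration $n-\sum_je_{u_j}$. The factor $\zeta'$ is defined in the same way from the primed markers. The matrix $\mathcal H_i$ is symmetric, and it is a direct sum of finite blocks labeled by the particle number.

The map $V_i$ joins slice $i$ to the next one. It is a product of the following maps, one for each junction $(j-1,j)$ at that time that involves an active index. States with a marker outside its box are set to zero.
\begin{itemize}
\item If both indices are active, the basis vector is kept.
\item If only $j$ is active, $|n\rangle\mapsto\sum_{u,u'}f_{j-1}(u)f_{j-1}'(u')\,|n+e_u+e_{u'};u,u'\rangle$.
\item If only $j-1$ is active, $|n;u,u'\rangle\mapsto f_j(u)f_j'(u')\,|n-e_u-e_{u'}\rangle$.
\item At the start of the paths, $|n\rangle\mapsto|n+e_0;0,0\rangle$. At their end, $|n;u,u'\rangle\mapsto|n-e_y\rangle$ if $u=u'=y$, and zero otherwise.
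\end{itemize}
Each of these is an isometry or the adjoint of one, combined with projections. By separation they act on disjoint sets of sites, so $\|V_i\|\le1$. H\"older's inequality for Schatten norms, with all exponents equal to $M$, now gives
\begin{equation}
\Tr\left[V_{M-1}e^{-\ell\mathcal H_{M-1}}\cdots V_0e^{-\ell\mathcal H_0}\right]
\le\prod_{i=0}^{M-1}\left(\Tr e^{-\beta\mathcal H_i}\right)^{1/M}.
\label{holder}
\end{equation}

\subsection{Cost of an encounter}
\label{sec:cost}

Consider first a slice with one active index, and drop that index. Two markers on the same site can point either to two different bosons or to the same boson. We separate these two channels by the isometry
\begin{equation}
\begin{aligned}
\Theta|n;u,u'\rangle&=|n-e_u-e_{u'};u,u'\rangle_{\rm d}\qquad(u\ne u'),\\
\Theta|n;u,u\rangle&=\sqrt{\frac{n_u-1}{n_u}}\;|n-2e_u;u,u\rangle_{\rm d}+\frac1{\sqrt{n_u}}\;|n-e_u;u\rangle_{\rm s}.
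\end{aligned}
\label{iso}
\end{equation}
With $\mathcal F$ the Fock space, the channel d is $\mathcal F\otimes\ell^2(B\times B')$ and the channel s is $\mathcal F\otimes\ell^2(B\cap B')$. Let $\Delta$ be the projection onto $u=u'$ in the channel d. Let $\hat n$ be the Fock occupation at the marker in the channel s. Then
\begin{equation}
\mathcal H=\Theta^\dagger(H_{\rm d}\oplus H_{\rm s})\Theta,\qquad
\begin{aligned}
H_{\rm d}&=H+h+h'-U\Delta,\\
H_{\rm s}&=H+\mu-U\hat n+2zr\lambda_R-\frac{r^2}{t}A_{B\cap B'} .
\end{aligned}
\label{channels}
\end{equation}

We check this identity element by element. For $u\neq u'$ the three energies in Eq.~\eqref{diag} combine to $E(n-e_u-e_{u'})$. For $u=u'$ they give
\[
2E(n-e_u)-E(n)=E(n-2e_u)-U=E(n-e_u)+\mu-U(n_u-1),
\]
so both channels have the required diagonal element. When $n_u=1$ only the channel s occurs.

Next take a hop $v\to w$ with both markers initially at $v$. Up to the sign, Eq.~\eqref{offdiag} gives
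\begin{equation}
t(n_v-1)\sqrt{\frac{n_w+1}{n_v}},\qquad
r\sqrt{\frac{n_v-1}{n_v}},\qquad
\frac{r^2}{t\sqrt{n_v(n_w+1)}}
\end{equation}
when no marker, one given marker, or both markers move. For $n_v\ge2$, the first number is the sum of $t(n_v-2)\sqrt{(n_w+1)/n_v}$ from $H$ in the channel d and $t\sqrt{(n_w+1)/n_v}$ from $H$ in the channel s. For $n_v=1$ this transition is absent on both sides. The second number comes from $h$ or $h'$, and the third from $A_{B\cap B'}$. Hops that end with both markers at $w$ are the transposes of these. For any other hop, Eq.~\eqref{offdiag} gives $-r$ if a marker moves, and otherwise the matrix element of $H$ for the unmarked bosons. This proves Eq.~\eqref{channels}.

The term $-U\hat n$ in $H_{\rm s}$ is unbounded below. However, Eq.~\eqref{iso} implies
\begin{equation}
\Theta^\dagger(0\oplus\hat n)\Theta=\Theta^\dagger(\Delta\oplus0)\Theta .
\label{swap}
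\end{equation}
Indeed, both sides are diagonal, equal $(n_u-1)/n_u$ when $u=u'$, and vanish otherwise. We may therefore add $(q+1)U\hat n$ to $H_{\rm s}$ and subtract $(q+1)U\Delta$ from $H_{\rm d}$ without changing $\mathcal H$.

The channel d now contains the contact attraction $-(q+2)U\Delta$. Apply Lemma~\ref{box}(c) to each marker with the other one fixed, and average the two bounds. This gives
\[
\Delta\le(1+\varepsilon)\frac G{2zr}(h+h')+C_\varepsilon R^{-3}.
\]
Choose $\varepsilon$ so that $\theta(1+\varepsilon)=(1+\theta)/2$. By Eq.~\eqref{cond1},
\begin{equation}
H_{\rm d}-(q+1)U\Delta\ge H+\frac{1-\theta}2(h+h')-\frac{Cr}{R^3} .
\label{dbound}
\end{equation}

In the channel s we use $A_{B\cap B'}\le z$ and $E(n+q)-E(n)=q(Un-\mu)+Uq(q-1)/2$. If $R^2\ge C/\chi$, then Eq.~\eqref{cond2} gives $\kappa-2zr(1-\lambda_R)\ge r/R^2$. Hence
\begin{equation}
H_{\rm s}+(q+1)U\hat n\ge H+E(\hat n+q)-E(\hat n)+\frac r{R^2} .
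\label{sbound}
\end{equation}
The extra on-site energy cannot increase the statistical sum. For any set $S$ of sites,
\begin{equation}
\Tr\exp\Big(-\beta H-\beta\sum_{u\in S}\left[E(n_u+q)-E(n_u)\right]\Big)\le Z .
\label{shift}
\end{equation}
To prove this, expand the left side in closed histories and add $q$ particles to every site of $S$ at all times. This map is injective. It turns the diagonal weight into that of $H$, and it does not decrease any hop amplitude.

Now let the slice have several active indices. Their regions $B_j\cup B_j'$ are disjoint and not adjacent, so each on-site term and each hop involves at most one of them. The preceding identities therefore hold for each index, with the tensor product of the isometries \eqref{iso} and a single copy of $H$. By the min--max principle, $\Tr e^{-\beta\Theta^\dagger K\Theta}\le\Tr e^{-\beta K_0}$ whenever $K\ge K_0$. We take for $K_0$ the operator given by the right sides of Eqs.~\eqref{dbound} and \eqref{sbound}.

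In $K_0$ the markers of the channel d decouple from the Fock space. The markers of the channel s are static and occupy distinct sites, so Eq.~\eqref{shift} applies. Summing over the channel of each index, and using Eq.~\eqref{mix} with $\beta\ge\ell_0$, we obtain
\begin{equation}
\Tr e^{-\beta\mathcal H_i}\le Z\left[e^{C\beta r/R^3}\Big(1+\frac1R\Big)^2+\frac1R\right]^{|\mathcal A_i|}.
\label{trace}
\end{equation}

\subsection{Long-range phase coherence}
\label{sec:lro}

We have $\sum_i|\mathcal A_i|=\mathcal N$ and $\beta r/(MR^3)=\ell r/R^3\le C\ln R/R$. Equations \eqref{transfer}, \eqref{holder} and \eqref{trace} therefore give
\begin{equation}
I(\Gamma,\Gamma')\le CR^6Z\exp\left[C_2\Big(\delta^2+\frac{\ln R}R\Big)\mathcal N\right].
\end{equation}
If $j$ is active, the corresponding values of $Y$ and $Y'$ differ by at most $2R/\sigma=2/\delta$ in each coordinate. A guide uses each $Y_j$ at most twice, so $\mathcal N\le2N_{2/\delta}$.

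Choose first $\delta$ small and then $R=\lceil C_3\chi^{-1/2}\rceil$ with $C_3$ large, so that the earlier requirements on $R$ hold and
\[
2C_2\Big(\delta^2+\frac{\ln R}R\Big)\le c_0\Big(\frac\delta2\Big)^{3/2}.
\]
Both $\delta$ and $C_3$ depend only on $\theta$ and the lattice. Lemma~\ref{guide} gives $\mathbb E\,I\le CR^6Z$. By Eq.~\eqref{cs}, $Z_y/Z\ge cR^{-6}$ for each of the $cL^3$ admissible sites $y$. Equation~\eqref{order} then yields, for large $L$,
\begin{equation}
\rho_0\ge cR^{-6}\ge c\chi^3 .
\label{final}
\end{equation}
The only restriction on the temperature was Eq.~\eqref{lowT}. It holds when $T\le cr\chi/\ln(2/\chi)$.

\section{Results}

The lattice data are collected in Table~\ref{tab}. The values of $G$ are Watson's integrals \cite{watson}.

\begin{table}[h]
\caption{\label{tab}Lattice data, with $c_i=\cos k_i$. The last two columns are sufficient conditions for low-temperature condensation, from Corollaries~\ref{filling} and \ref{diagram}.}
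\begin{ruledtabular}
\begin{tabular}{lccccc}
 & $z$ & $\lambda(\mathbf k)$ & $G$ & every filling & $\mu/U=1$\\ \hline
SC & 6 & $(c_1+c_2+c_3)/3$ & $1.51639$ & $U/t\le3.95$ & $t/U\ge0.096$\\
BCC & 8 & $c_1c_2c_3$ & $1.39320$ & $U/t\le5.74$ & $t/U\ge0.065$\\
FCC & 12 & $(c_1c_2+c_2c_3+c_3c_1)/3$ & $1.34466$ & $U/t\le8.92$ & $t/U\ge0.041$
\end{tabular}
\end{ruledtabular}
\end{table}

Section~\ref{sec:method} has proved our main statement.

\begin{theorem}\label{main}
For each of the three lattices and each $\theta\in(0,1)$ there is $c>0$ with the following property. Suppose that Eqs.~\eqref{cond1} and \eqref{cond2} hold for some $r>0$, $\chi\in(0,1]$ and integer $q\ge0$. Then
\[
\rho_0\ge c\chi^3\qquad\text{for all}\quad0<T\le\frac{c\,r\chi}{\ln(2/\chi)}\quad\text{and all even }L\ge L_0(\theta,\chi).
\]
\end{theorem}

Since $L_0$ does not depend on $T$, the bound also holds in the limit $T\to0$ at fixed $L$, that is, for the ground state.

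To draw the phase diagram, put $\nu=\mu+zt$ and write $H=H_{\rm kin}+H_{\rm int}-\nu\sum_xn_x$, where
\[
H_{\rm kin}=t\sum_{\langle x,y\rangle}(a_x^\dagger-a_y^\dagger)(a_x-a_y),\qquad H_{\rm int}=\frac U2\sum_xn_x(n_x-1).
\]
We use a standard energy--entropy inequality. In the eigenbasis of $H$, the bound $e^{-s}\ge1-s$ gives $\langle QQ^\dagger\rangle\ge\langle Q^\dagger Q\rangle-\beta\langle Q^\dagger[H,Q]\rangle$. For $Q=a_x$ or $Q=b$ this reads
\begin{equation}
\langle Q^\dagger[H,Q]\rangle\ge-T .
\label{eeb}
\end{equation}

\begin{corollary}\label{diagram}
The system condenses at all sufficiently low temperatures if
\begin{equation}
\mu>-zt\qquad\text{and}\qquad GU<zt+\sqrt{zt(\mu+zt)} .
\label{region}
\end{equation}
For $\mu\ge0$ this is the condition
\begin{equation}
\frac{zt}U>\frac{G^2}{2G+\mu/U}.
\label{curve}
\end{equation}
If $\mu<-zt$, the system does not condense at any temperature.
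\end{corollary}

\emph{Proof.} For $q=0$ we have $\kappa=\nu-z(r-t)^2/t$. Under Eq.~\eqref{region}, any $r$ slightly below $t+\sqrt{\nu t/z}$ satisfies $GU<zr$ and $\kappa>0$. Theorem~\ref{main} then applies. For the last statement, Eq.~\eqref{eeb} with $Q=b$ gives
\[
\nu\langle b^\dagger b\rangle+T\ge\frac U{|\Lambda|}\sum_{x,y}\langle a_y^\dagger n_xa_x\rangle\ge0,
\]
because $e^{-\beta H}$ has nonnegative matrix elements. Thus $\langle b^\dagger b\rangle\le T/|\nu|$ when $\nu<0$. $\square$

For $U\le zt/G$, the onset of low-temperature condensation is therefore exactly at $\mu=-zt$, and no Mott lobe interrupts the condensed phase at any larger $\mu$. At large $\mu/U$ the curve \eqref{curve} decays as $G^2U/\mu$. The tips of the mean-field Mott lobes follow the same law, $zt/U\simeq U/(4\mu)$, with a smaller coefficient \cite{fisher}.

Even after the hopping is scaled by $z$, the region \eqref{region} is largest for FCC and smallest for SC. This is the order found for the critical temperatures in Ref.~\cite{zk}. Here it is an ordering of the proved regions, and we do not claim it for the true phase boundaries.

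\begin{corollary}\label{filling}
Fix $\rho>0$, and choose $\mu$ for each $L$ and $T$ so that $\langle n_x\rangle=\rho$. The system condenses at all sufficiently low temperatures if
\begin{equation}
GU<zt+\sqrt{ztU\max(\rho-1,0)} .
\end{equation}
In particular, it does so at every filling when $U<zt/G$.
\end{corollary}

\emph{Proof.} For fixed $r$ and $q$, the number $\kappa$ increases with $\mu$. It is therefore enough to find a lower bound on $\nu$ that satisfies Eq.~\eqref{region} and is uniform in large $L$ and small $T$. Summing Eq.~\eqref{eeb} over $Q=a_x$ gives
\begin{equation}
\nu\rho+T\ge\langle H_{\rm kin}+2H_{\rm int}\rangle/|\Lambda| .
\label{nubound}
\end{equation}
Since $\langle n_x^2\rangle\ge\rho^2$, we get $\nu\ge U(\rho-1)-T/\rho$. This settles the case $\rho>1$.

For $\rho\le1$, fix an integer $s\ge2/\rho$. Cut the lattice lines parallel to one vector of $\mathcal D$ into chains of between $s$ and $2s$ sites, and drop all other bonds from $H_{\rm kin}$. Let $\epsilon_2$ be the least two-particle energy of $H_{\rm kin}+H_{\rm int}$ on such chains, with no symmetry imposed. It is positive, because zero kinetic energy forces a constant wave function, which has positive interaction energy.

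Group $N$ particles on a chain into pairs and drop the repulsion between the groups. Their energy is then at least $\lfloor N/2\rfloor\epsilon_2\ge(N-1)\epsilon_2/2$. The right side of Eq.~\eqref{nubound} is thus at least $(\rho-1/s)\epsilon_2/2$. Hence $\nu\ge\epsilon_2/4-T/\rho$. $\square$

For comparison, simulations place the Mott transition at unit filling on the SC lattice at $U/t\approx29.3$ \cite{qmc}. Our threshold is sufficient but not sharp.

We turn to high temperatures, where exponential clustering is known \cite{tkg}. To match Theorem~\ref{main} we need a threshold with explicit dependence on the filling. Let $\pi_n=e^{-\beta E(n)}/Z_1$ be the occupation law of an isolated site, and let $n_{\rm at}$ be its mean.

\begin{theorem}\label{normal}
If $\eta\equiv3^{1/3}(1+n_{\rm at})\,zt/T<1$, then for $x\ne y$ at graph distance $d(x,y)$,
\[
0\le\langle a_x^\dagger a_y\rangle\le3^{1/3}(1+n_{\rm at})\,\frac{\eta^{\,d(x,y)}}{1-\eta}.
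\]
\end{theorem}

\emph{Proof.} The law $\pi$ is log-concave, so $\sum_{n\ge j}\pi_n/\pi_j$ is nonincreasing in $j$. The probability law $\sum_{n\ge j}\pi_n/(1+n_{\rm at})$ is therefore stochastically smaller than $\pi_j$. Using $\binom{n+d}d=\sum_{j\le n}\binom{j+d-1}{d-1}$ and induction on $d$, we get
\begin{equation}
\sum_n\pi_n\frac{(n+d)!}{n!}\le d!\,(1+n_{\rm at})^d .
\label{moments}
\end{equation}

Expand $Z\langle a_x^\dagger a_y\rangle$ in histories. Draw an arrow for each hop and an extra arrow from $y$ to $x$. Every site $u$ then has equally many incoming and outgoing arrows, say $d_u$. Let $\mathcal G$ be the connected component of the extra arrow, with vertex set $S$ and with $k_{uv}$ hops from $u$ to $v$. By positivity of the weights, the histories outside $S$ contribute at most $Z/Z_1^{|S|}$.

Fix the hop times in $\mathcal G$. The history of a site $u\in S$ is then determined by its occupation at any one time $\tau$. Its square-root factors multiply to the product of the occupations just after its $d_u$ arrivals. This product is at most $(n_u(\tau)+d_u)!/n_u(\tau)!$ for every $\tau$. Jensen's inequality gives $e^{-\int E(n_u)d\tau}\le\beta^{-1}\int e^{-\beta E(n_u(\tau))}d\tau$. By Eq.~\eqref{moments}, the site contributes at most $Z_1d_u!\,(1+n_{\rm at})^{d_u}$. Integrating over the hop times, we find
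\[
\langle a_x^\dagger a_y\rangle\le\sum_{\mathcal G}\prod_{u,v}\frac{(\beta t)^{k_{uv}}}{k_{uv}!}\prod_{u\in S}d_u!\,(1+n_{\rm at})^{d_u}.
\]

By the BEST theorem \cite{best}, a connected balanced directed multigraph with labeled arrows has at least $\prod_u(d_u-1)!$ Eulerian circuits. Cut these at the extra arrow and forget the labels. This gives at least $\prod_u(d_u-1)!/\prod k_{uv}!$ distinct walks from $x$ to $y$, each of which determines $\mathcal G$. For a walk of length $l$ we have $\sum_ud_u=l+1$, and so $\prod_ud_u\le3^{(l+1)/3}$. There are at most $z^l$ walks of length $l$, and the sum over $l\ge d(x,y)$ proves the bound. $\square$

\begin{corollary}\label{Tc}
There is $c>0$, depending only on the lattice, with the following property. Let $zt\le U$ and $zt\mu\ge8G^2U^2$. Then the system condenses for $T\le c\,zt\mu/U$ and does not condense for $T\ge3zt\mu/U$. Every transition temperature therefore satisfies
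\begin{equation}
c\,\frac{zt\mu}U\le T_c\le3\,\frac{zt\mu}U .
\end{equation}
\end{corollary}

\emph{Proof.} Put $\bar t=zt/U\le1$ and $\bar n=\mu/U$, so that $\bar n\ge8G^2>14$. Choose
\[
q+2=\left\lfloor\frac{\bar t\,\bar n}{4G^2}\right\rfloor\ge2,\qquad r=\frac{(q+2)GU}z,\qquad\theta=\frac12 .
\]
Then Eq.~\eqref{cond1} holds, and
\[
\frac\kappa U\ge(q+2)\left[\frac{\bar n}2-\frac{q+2}2-\frac{G^2(q+2)}{\bar t}\right]\ge\frac{(q+2)\bar n}8\ge\frac rU .
\]
Theorem~\ref{main} applies with $\chi=1$. Since $r\ge t\mu/(8GU)$, the lower bound follows.

For the upper bound let $n_1=\lceil\bar n\rceil+1$. For $n\ge1$ we have $\pi_{n-1}-\pi_n\ge\beta U(n-n_1)\pi_n$. Multiply by $n-n_1$ and sum over $n>n_1$. The left side sums to at most one, so $\sum_{n>n_1}(n-n_1)^2\pi_n\le T/U$. Hence $n_{\rm at}\le\bar n+2+\sqrt{T/U}$. For $T\ge3zt\bar n$ this gives $\eta\le3^{1/3}(17/42+42^{-1/2})<1$, and Theorem~\ref{normal} applies. $\square$

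In this regime $t\mu/U$ is, to leading order, the phase stiffness of the rotor action of Ref.~\cite{zk}. Corollary~\ref{Tc} shows that it sets the scale of the critical temperature of the full Hamiltonian.

\section{Conclusions}

We have proved that the Bose--Hubbard model condenses at positive temperature on the SC, BCC and FCC lattices, throughout the region \eqref{region}. The two inequalities behind this region have a simple meaning. When two inserted worldlines follow different bosons, they feel a contact attraction, and Eq.~\eqref{cond1} says that it is too weak to bind them. This is where the Watson integral enters. When they follow the same boson, they pay the energy $\kappa$ of Eq.~\eqref{cond2}. Neither particle--hole symmetry nor a bipartite lattice is needed.

Several questions remain. We have not evaluated the constants $c$ in the lower bounds on $T_c$ and $\rho_0$. The temperature bound is of the right order in Corollary~\ref{Tc}, but is not expected to be so as $U\to0$ at fixed filling. The proof does not reach the narrow superfluid regions between the Mott lobes at small $t/U$. It also does not treat the canonical ensemble or the helicity modulus. An inserted path that adapts to the other bosons is a natural way to try to enlarge the region.

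\section{Appendix}

\emph{Proof of Lemma~\ref{box}.} Consider the whole cube $\{u\in\mathbb Z^3:|u|_\infty<R\}$ with the steps $\mathcal D$. The step set is invariant under coordinate reflections, and each step changes each coordinate by at most one. The adjacency matrix of the cube therefore has the orthonormal eigenbasis
\begin{equation}
R^{-3/2}\prod_{i=1}^3\sin\left[\alpha p_i(u_i+R)\right],\qquad\mathbf p\in\{1,\dots,2R-1\}^3,
\label{sines}
\end{equation}
with eigenvalues $z\lambda(\alpha\mathbf p)$.

The formulas in Table~\ref{tab} show that the largest eigenvalue is $z\lambda_R$, with multiplicity $1$, $4$ and $2$ for SC, BCC and FCC. They also show that all other eigenvalues are smaller by at least $c/R^2$. The cube splits into $1$, $4$ and $2$ invariant parts, one in each coset of $X$, and $B$ is one of them. The restriction of $\prod_i\cos(\alpha u_i)$ to each part is a top eigenvector. Hence the top eigenvalue is simple on each part, which proves (a).

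The cosine product has norm at most $(2R)^{3/2}$, equals one at the origin, and is at least $\sin^3\alpha\ge R^{-3}$ on $B$. This gives the first two bounds in (b). Next,
\[
\sum_{d\in\mathcal D}\|f-f(\cdot-d)\|^2=2z(1-\lambda_R)\le C/R^2 .
\]
A vector $s\in2\mathbb Z^3$ is a sum of at most $C|s|$ steps, so $\|f-f(\cdot-s)\|\le C|s|/R$. The last bound in (b) follows from $\langle f,f(\cdot-s)\rangle=1-\frac12\|f-f(\cdot-s)\|^2$.

For (c), let $\Pi$ be the spectral projection of $h$ onto $[0,ar/R^2]$. The function $\lambda$ attains its maximum at finitely many nondegenerate points. The number of modes \eqref{sines} in this energy range is therefore bounded by a constant $C(a)$ independent of $R$. Thus $\Pi(u,u)\le C(a)R^{-3}$ and $|\Pi\varphi(u)|^2\le C(a)R^{-3}\|\varphi\|^2$. Extend $\psi=(1-\Pi)\varphi$ by zero to $X$. The Cauchy--Schwarz inequality gives
\[
|\psi(u)|^2\le\frac Gz\langle\psi,(z-A)\psi\rangle
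=\frac G{zr}\left\langle\psi,\left[h+zr(1-\lambda_R)\right]\psi\right\rangle
\le\Big(1+\frac Ca\Big)\frac G{zr}\langle\varphi,h\varphi\rangle .
\]
Finally, $|\varphi(u)|^2\le(1+a^{-1})|\psi(u)|^2+(1+a)|\Pi\varphi(u)|^2$. Taking $a$ large proves (c). $\square$

\emph{Proof of Lemma~\ref{guide}.} We use random drifts on dyadic blocks, following H\"aggstr\"om and Mossel \cite{hm}. Let $\xi_{k,l}$, for $k,l\ge0$, be independent and uniform on $[-1,1]^2$. Set
\[
Y_{j+1}-Y_j=\sum_{k\ge0}2^{-k/3}\,\xi_{k,\lfloor j/2^k\rfloor}.
\]
The increments are bounded by $(1-2^{-1/3})^{-1}<5$. Let $\mathcal S_i$ be generated by the variables $\xi_{k,l},\xi'_{k,l}$ with $l2^k<i$. The event $\mathcal E_i=\{|Y_i-Y_i'|_\infty\le D\}$ belongs to $\mathcal S_i$.

For $j-i\ge2$, choose $k$ with $2^{k+1}\le j-i<2^{k+2}$. The interval $[i,j)$ contains a full block $[l2^k,(l+1)2^k)$. The variable $\xi_{k,l}$ is independent of $\mathcal S_i$ and enters $Y_j$ with coefficient $2^{2k/3}$. Conditioning on all other variables gives
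\[
\mathbb P(\mathcal E_j\mid\mathcal S_i)\le\min\left\{1,\;D^2\Big(\frac4{j-i}\Big)^{4/3}\right\}.
\]
It follows that $1+\sum_{j>i}\mathbb P(\mathcal E_j\mid\mathcal S_i)\le C_4D^{3/2}$, with $C_4$ absolute.

Expand $e^{sN_D}=\prod_j[1+(e^s-1)\mathbf 1_{\mathcal E_j}]$ and condition successively on the ordered indices, as in Khas'minskii's lemma. This yields
\[
\mathbb E\,e^{sN_D}\le\sum_{n\ge0}\left[(e^s-1)\,C_4D^{3/2}\right]^n .
\]
The sum is at most $2$ for $s=c_0D^{-3/2}$ with $c_0$ small. $\square$

\end{document}
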